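\documentclass[reqno,11pt]{amsart}
\usepackage{amsfonts,amssymb,a4}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\p}{\partial}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}

\begin{document}

\title[Identifiability with unknown interfaces]{Global identifiability of discontinuous fluid parameters and conductivities with unknown interfaces}
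\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study acoustic tomography of a moving fluid in $\R^n$, $n\ge3$, whose sound speed, density, velocity and absorption are piecewise smooth and jump across unknown Lipschitz interfaces. We prove that the Dirichlet--to--Neumann maps at three frequencies, measured on an arbitrary open part of the boundary, determine all four parameters. At frequency zero we obtain uniqueness in the Calder\'on problem for piecewise smooth conductivities, with no knowledge of the interfaces or of a background. Both results rest on a local uniqueness theorem for first order perturbations of the Laplacian, which we derive from a maximum principle for the $\bar\p$ equation satisfied by complex geometric optics solutions.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $\Omega\subset\R^n$, $n\ge3$, be a bounded connected open set with Lipschitz boundary. It is filled with a fluid of sound speed $c$, density $\rho$, velocity $v$ and absorption $\alpha(x,\omega)=\omega^{\sigma(x)}\alpha_0(x)$. In the model of \cite{AN,Liu}, the amplitude of a pressure wave of frequency $\omega$ solves
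\begin{equation}\label{model}
L_\omega u:=-\nabla\cdot\Big(\frac1\rho\nabla u\Big)-\frac{2i\omega}{\rho c^2}\,v\cdot\nabla u-\frac1\rho\Big(\frac{\omega^2}{c^2}+\frac{2i\omega\alpha}{c}\Big)u=0\quad\text{in }\Omega .
\end{equation}
We have divided the equation of those papers by $\rho$, so that it keeps its meaning when $\rho$ jumps. By a \emph{fluid} we mean real, bounded, measurable $c,\rho,v,\alpha_0,\sigma$ such that $c$, $\rho$ and $|\sigma|$ have positive lower bounds. Let $\cB_\omega$ be the bilinear form of $L_\omega$ on $H^1(\Omega)$. At the frequencies used for measurements we require the following.

\medskip
\textbf{Assumption A.} The only solution of \eqref{model} in $H^1_0(\Omega)$ is zero.
\medskip

By the Fredholm alternative, each $f\in H^{1/2}(\p\Omega)$ is then the trace of a unique solution $u_f\in H^1(\Omega)$. Fix a nonempty relatively open set $\Gamma\subset\p\Omega$. The local Dirichlet--to--Neumann map is defined by
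\[
\langle\Lambda^\Gamma_\omega f,g\rangle=\cB_\omega(u_f,u_g),\qquad f,g\in H^{1/2}(\p\Omega)\text{ supported in }\Gamma .
\]
It records the flux $\rho^{-1}\p_\nu u_f$ on $\Gamma$. The inverse problem is to recover the fluid from this map at a few frequencies.

With data on the whole boundary, Agaltsov \cite{Ag} and Agaltsov and Novikov \cite{AN} solved this problem for $c,v\in W^{1,\infty}$ and $\rho\in C^2$. B.~Liu \cite{Liu} lowered the assumptions to $c,v\in H^1\cap L^\infty$ and $\rho\in H^2\cap W^{1,\infty}$. This admits some discontinuities, but a function in $H^1$ cannot jump across a hypersurface. Thus layered water, a vessel in tissue, or any other meeting of two different materials is excluded.

The purpose of this paper is to allow all the parameters to jump, across interfaces that are themselves unknown.

\begin{defn}\label{defps}
Extend a finite family of bounded functions on $\Omega$ by zero to $\R^n$. The family is \emph{piecewise smooth} in an open set $Y\subset\R^n$ if there is a relatively closed set $\Sigma\subset Y$ with $\mathcal H^{n-1}(\Sigma)=0$ such that the following holds. Each point of $Y\setminus\Sigma$ lies on a Lipschitz graph $S$, which cuts a cylindrical neighbourhood $V$ of the point into two connected open sets $V^\pm$, and on each of $V^\pm$ the functions agree a.e.\ with functions in $C^\infty(V)$.
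\end{defn}

There need not be a jump across $S$, and $V$ can be taken as small as we wish. The main example is a partition of $\Omega$ into finitely many Lipschitz domains, with the restriction of a smooth function on each. Here $\Sigma$ is the set where three or more pieces meet, counting the exterior as a piece. It is $\mathcal H^{n-1}$--null because a Lipschitz domain has density $1/2$ at almost every boundary point. Edges, cusps, and infinitely many interfaces accumulating on $\Sigma$ are also allowed.

Our main result is the following. No relation between the interfaces of the two fluids is assumed.

\begin{thm}\label{main}
Let two fluids satisfy Assumption A and have the same map $\Lambda^\Gamma_\omega$ at three distinct frequencies $\omega_1,\omega_2,\omega_3>0$. If both are piecewise smooth in $\R^n$, then
\[
c_1=c_2,\qquad\rho_1=\rho_2,\qquad v_1=v_2,\qquad\alpha_1=\alpha_2\qquad\text{a.e.\ in }\Omega .
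\]
More generally, suppose only that both are piecewise smooth in an open set $Y$ which meets $\Gamma$ and for which $Y\cap\Omega$ is connected. Then these equalities hold a.e.\ in $Y\cap\Omega$.
\end{thm}

At $\omega=0$, \eqref{model} is the conductivity equation $\nabla\cdot\gamma\nabla u=0$ with $\gamma=1/\rho$. The same proof settles the Calder\'on problem in the piecewise smooth class.

\begin{thm}\label{calderon}
Let $\gamma_1,\gamma_2\in L^\infty(\Omega;\C)$ satisfy $\Re\gamma_j\ge\gamma_0>0$ and have the same local Dirichlet--to--Neumann map on $\Gamma$. If both are piecewise smooth in $\R^n$, then $\gamma_1=\gamma_2$ a.e.\ in $\Omega$. If both are piecewise smooth in a set $Y$ as in Theorem \ref{main}, then $\gamma_1=\gamma_2$ a.e.\ in $Y\cap\Omega$.
\end{thm}

Without absorption fewer frequencies suffice, as in \cite{Ag,AN,Liu}.

\begin{thm}\label{fewer}
If $\alpha_1=\alpha_2=0$, then Theorem \ref{main} holds with two distinct positive frequencies. If in addition $\rho_1=\rho_2$, it holds with one.
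\end{thm}

\textbf{Remark.} To our knowledge these results are new even when $\Gamma=\p\Omega$ and there is a single smooth interface. Their second halves allow a medium that is merely measurable outside $Y$. Nothing can be concluded there, since uniqueness fails for measurable conductivities in dimension three \cite{O2}. We do use smoothness within each piece, so our class does not contain that of \cite{Liu}.

\medskip
The theorems are proved by moving inward from $\Gamma$, one small neighbourhood at a time. Each step uses the following general result, in which $P^t$ denotes the formal transpose of $P$.

\begin{thm}\label{local}
Let $P_j=-\Delta+B_j\cdot\nabla+q_j$, $j=1,2$, have smooth complex coefficients in an open set $V\subset\R^n$, $n\ge3$. Let $\mathbf B\subset V$ be an open ball on which $P_1=P_2$, and let $x_0\in V\cap\p\mathbf B$. Assume that for every $\chi\in C_0^\infty(V)$ there is $C$ such that
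\begin{equation}\label{cross}
\Big|\int\chi^2(P_2u_1)u_2\,dx\Big|\le C\big(\|u_1\|_{C^1(K')}\|u_2\|_{C^1(K)}+\|u_1\|_{C^1(K)}\|u_2\|_{C^1(K')}\big)
\end{equation}
whenever $P_1u_1=0$ and $P_2^tu_2=0$ near $K$. Here $K=\supp\chi$ and $K'=\supp\nabla\chi\setminus\mathbf B$. Then near $x_0$ we have $P_2=e^{-\varphi}P_1e^{\varphi}$, where $\varphi$ is smooth and vanishes on $\mathbf B$.
\end{thm}

The norm $\|u\|_{C^1(K)}$ means $\sup_K(|u|+|\nabla u|)$. Equality of the measurements implies \eqref{cross}, however rough the media are outside $V$.

Let us place these results among the known ones. Uniqueness for smooth conductivities is due to Sylvester and Uhlmann \cite{SU}. It was extended to Lipschitz conductivities \cite{CR}, to $W^{1,n}$ \cite{Ha,CJLT1}, and in recent preprints to $W^{1,2}\cap L^\infty$ and to certain H\"older classes \cite{CJLT2,ML}. None of these classes contains a function with a jump. In the plane, all bounded measurable conductivities are determined \cite{AP}. For $n\ge3$, the results with jumps known to us require a piecewise analytic or piecewise polynomial conductivity \cite{KV2,Ca}, or an inclusion in a known background \cite{Is}.

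Concerning partial data, \cite{KSU} treats boundary sets subject to a geometric condition. The preprint \cite{O1} proves uniqueness from an arbitrary boundary patch for metrics and conductivities that are smooth throughout the domain. The preprint \cite{UW} concerns the determination of a potential near a boundary point in dimension three. These two works are the closest to Theorem \ref{local}. We use neither of them.

Our proof of Theorem \ref{local} starts from the treatment of the linearized local problem by Dos Santos Ferreira, Kenig, Sj\"ostrand and Uhlmann \cite{DKSU}. After an inversion, the data show that a Fourier--Laplace transform is exponentially small in a cone, and in \cite{DKSU} this decay is propagated by analyticity. In the nonlinear problem the exponentials must be replaced by complex geometric optics solutions. These are not holomorphic in the complex frequency $\zeta$, and their remainders are only polynomially small. They do satisfy the $\bar\p$ equation of \cite{BC,NA,HN}, which couples only frequencies with the same real part. Our main observation is that this is enough for a maximum principle with weights depending on $\Re\zeta$. It carries the exponential decay to frequencies so large that the remainders no longer matter.

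The paper is organized as follows. Section \ref{cgo} constructs the complex geometric optics solutions. Section \ref{propagation} contains the maximum principle, and Section \ref{prooflocal} the proof of Theorem \ref{local}. Theorems \ref{main}, \ref{calderon} and \ref{fewer} are proved in Section \ref{global}. Appendix \ref{boundary} determines the Taylor series of the coefficients on an interface.

\section{Construction of complex geometric optics solutions}\label{cgo}

Let $\BB=B(0,1)$ and $N=n+2$. In this section $P=-\Delta+W$, where $W=B\cdot\nabla+q$ and $B,q\in C_0^\infty(B(0,3/4))$. The dot product on $\C^n$ is bilinear. Put
\[
\cZ=\{\zeta\in\C^n:\zeta\cdot\zeta=0,\ |\zeta|>1\},\qquad S_a=\{\zeta\in\cZ:\Re\zeta=a\}.
\]
Each nonempty $S_a$ is a sphere of dimension $n-2$. For a holomorphic curve $\zeta(z)$ in $\cZ$, with derivative $\dot\zeta$, we set
\[
\cE(\zeta)=\frac{\min\{|\dot\zeta|,\ 1+|\dot\zeta-\zeta|\}}{|\zeta|}.
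\]

The solutions below are those of Faddeev and of \cite{SU}, and (ii) is the classical $\bar\p$ equation. We include the proof because we need the bound for $\nu_z$ in this precise form.

\begin{prop}\label{propcgo}
Suppose that $\|B\|_{C^N}+\|q\|_{C^N}$ is smaller than a dimensional constant. Then there are solutions $u(\zeta)=e^{\zeta\cdot x}\mu(\zeta)\in H^N(\BB)$ of $Pu=0$, of class $C^1$ in $\zeta\in\cZ$, with the following properties.
\begin{enumerate}
\item[(i)] $\|\mu(\zeta)\|_{H^N(\BB)}\le C$.
\item[(ii)] Along a holomorphic curve in $\cZ$,
\[
\p_{\bar z}u(\zeta(z))=\int_{S_{\Re\zeta(z)}}u(w)\,d\nu_z(w),
\]
where the complex measure $\nu_z$ has total variation at most $C\cE(\zeta)$.
\item[(iii)] Let $\theta=\theta_1+i\theta_2$ with $\theta_1,\theta_2\in\R^n$ orthonormal. If $|\zeta-\tau\theta|\le\lambda$ and $1\le\lambda\le\tau/2$, then $\|\mu(\zeta)-e^{\Phi}\|_{H^N(\BB)}\le C(\lambda/\tau)^{1/2}$, where
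\[
\Phi(x)=\frac1{4\pi}\int_{\R^2}\frac{(\theta\cdot B)(x-y_1\theta_1-y_2\theta_2)}{y_1+iy_2}\,dy,\qquad 2\theta\cdot\nabla\Phi=\theta\cdot B .
\]
\end{enumerate}
The constant $C$ depends only on $n$, $B$ and $q$.
\end{prop}

\begin{proof}
For $f$ supported in $B(0,3/4)$, write $\tilde f(w)=\int e^{-w\cdot y}f(y)\,dy$. For $a\in\R^n\setminus\{0\}$ define
\[
\cG_af(x)=-(2\pi)^{-n}\int_{\R^n}\frac{e^{w\cdot x}\tilde f(w)}{w\cdot w}\,dk,\qquad w=a+ik .
\]
Then $-\Delta\cG_af=f$. For $\zeta\in S_a$, the operator $g_\zeta=e^{-\zeta\cdot x}\cG_ae^{\zeta\cdot x}$ is the Fourier multiplier $1/s_\zeta$, where $s_\zeta(k)=|k|^2-2i\zeta\cdot k$. This symbol vanishes on a sphere of codimension two and radius $|a|$, and $|s_\zeta(k)|$ is at least a constant times $|\zeta|+|k|$ times the distance to that sphere. Hence
\begin{equation}\label{symbol}
\sup_{k_0}\int_{|k-k_0|<1}\Big(\frac{|\zeta|+|k|}{|s_\zeta(k)|}\Big)^t\,dk\le C,\qquad t=1,\ \tfrac32 .
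\end{equation}
A spatial cutoff acts on the Fourier transform as convolution with a Schwartz function. So Schur's test and \eqref{symbol} give
\begin{equation}\label{gzeta}
\|g_\zeta f\|_{H^N(\BB)}\le C\min\big\{|\zeta|^{-1}\|f\|_{H^N},\ \|f\|_{H^{N-1}}\big\}.
\end{equation}
With $W_\zeta=B\cdot(\nabla+\zeta)+q$, it follows that $g_\zeta W_\zeta$ has norm at most $1/2$ on $H^N(\BB)$. We define $\mu(\zeta)=(I+g_\zeta W_\zeta)^{-1}1$, that is,
\begin{equation}\label{defu}
u(\zeta)=(I+\cG_aW)^{-1}e^{\zeta\cdot x},\qquad a=\Re\zeta .
\end{equation}
This is a solution, and (i) holds.

For (ii), use $\p_{a_j}=2\p_{\bar w_j}-i\p_{k_j}$ and $\p_{\bar w_j}(w\cdot w)^{-1}=2\pi\bar w_j\,\delta(w\cdot w)$. In the sense of distributions in $a$, we obtain
\[
\p_{a_j}\cG_af(x)=\frac{c_n}{|a|^2}\int_{S_a}\bar w_j\,e^{w\cdot x}\tilde f(w)\,dS(w)
\]
with a dimensional constant $c_n$. The right side is an operator into $H^N(\BB)$ that is norm continuous in $a$. Thus $\cG_aW$, and with it $u(\zeta)$, is of class $C^1$. In \eqref{defu} the exponential is holomorphic in $z$, and $\p_{\bar z}a=\overline{\dot\zeta}/2$. Since the inverse in \eqref{defu} is the same for all $w\in S_a$,
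\[
\p_{\bar z}u(\zeta)=-\frac{c_n}{2|a|^2}\int_{S_a}\overline{\dot\zeta\cdot w}\ \widetilde{Wu(\zeta)}(w)\,u(w)\,dS(w).
\]
Write $w=\zeta+ik$. By (i), $|\widetilde{Wu(\zeta)}(w)|\le C|\zeta|\langle k\rangle^{1-N}$. Also $\dot\zeta\cdot\zeta=0$ and $\zeta\cdot w=|k|^2/2$, so
\[
|\dot\zeta\cdot w|\le\min\{|\dot\zeta||k|,\ |\dot\zeta-\zeta||k|+|k|^2/2\}.
\]
The integrals of $\langle k\rangle^{3-N}=\langle k\rangle^{1-n}$ over $(n-2)$--spheres are uniformly bounded. This proves (ii).

For (iii), let $g^0$ be the multiplier $1/s^0$, where $s^0=-2i\theta\cdot k$. We have $|s_\zeta/\tau-s^0|\le C\lambda\langle k\rangle^2/\tau$, and
\[
|s^{-1}-s'^{-1}|\le C|s-s'|^{1/2}\big(|s|^{-3/2}+|s'|^{-3/2}\big).
\]
By \eqref{symbol} with $t=3/2$, it follows that $(\tau g_\zeta-g^0)f=O((\lambda/\tau)^{1/2})$ in $H^N(\BB)$, uniformly for $f$ in a bounded subset of $C_0^\infty(B(0,3/4))$. Liouville's theorem in the planes parallel to $\theta_1,\theta_2$ gives $g^0(\theta\cdot Be^\Phi)=1-e^\Phi$. Finally $W_\zeta e^\Phi=\tau\,\theta\cdot Be^\Phi+O(\lambda)$ in $H^N$. Together with \eqref{gzeta} these facts give
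\[
(I+g_\zeta W_\zeta)e^\Phi=1+O((\lambda/\tau)^{1/2}),
\]
and (iii) follows.
\end{proof}

\section{Propagation of exponential decay}\label{propagation}

Let $\cM$ be the set of pairs $(\zeta_1,\zeta_2)\in\cZ\times\cZ$ such that $\Re(\zeta_1+\zeta_2)=-\lambda e_n$ for some $\lambda>0$. We write
\[
\xi=\zeta_1+\zeta_2,\qquad p=\tfrac12\Re(\zeta_1-\zeta_2),\qquad\tau=|p|,
\]
and say that the pair lies \emph{over} $(\lambda,p)$. For a continuous function $F$ on $\cM$, let $F^*(\lambda,p)$ be the maximum of $|F|$ among the pairs over $(\lambda,p)$. Given $C_0,c_0>0$, let $\cF$ be the class of continuous functions $F$ on $\cM$ such that
\begin{enumerate}
\item[(a)] $|F|\le C_0(\lambda+\tau)$ everywhere;
\item[(b)] $|F|\le C_0e^{-c_0\lambda}$ when $\tau\le c_0\lambda$;
\item[(c)] along every holomorphic disc in $\cM$, $F$ is of class $C^1$ and
\[
|\p_{\bar z}F|\le C_0\big(\cE(\zeta_1)+\cE(\zeta_2)\big)F^*(\lambda,p).
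\]
\end{enumerate}
The goal of this section is to extend the decay in (b) to arbitrarily large $\tau/\lambda$, with a rate that does not deteriorate.

\begin{prop}\label{decay}
There are $c_1,C,R>0$, depending only on $n,C_0,c_0$, such that every $F\in\cF$ satisfies
\[
|F|\le C\tau^2e^{-c_1\lambda}\qquad\text{for }\lambda\ge1,\ \tau\ge R\lambda .
\]
\end{prop}

We begin with the substitute for the maximum principle.

\begin{lem}\label{disc}
Let $F\in\cF$ and let $\Psi(\lambda,p)$ be a real function. Consider a holomorphic disc in $\cM$, parametrized by $|z|\le\varrho_0$, on which $\cE(\zeta_1)+\cE(\zeta_2)\le E$ and
\begin{equation}\label{concave}
\Psi\le\Re h(z)-\cL|z|^2,\quad\text{with equality at }z=0,
\end{equation}
for some holomorphic $h$ and some $\cL>0$. Let $M>0$ be the value of $|F|e^{-\Psi}$ at the centre. If $F^*e^{-\Psi}\le M$ on the disc, then
\[
\min\{\cL\varrho_0,\ \cL^{1/2}\}\le4C_0E .
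\]
\end{lem}

\begin{proof}
The function $f=Fe^{-h}/M$ satisfies $|f(0)|=1$, $|f|\le e^{-\cL|z|^2}$ and $|\p_{\bar z}f|\le C_0E$. Let $\varrho=\min\{\varrho_0,\cL^{-1/2}\}$. The Cauchy--Pompeiu formula on $|z|\le\varrho$ gives
\[
1\le e^{-\cL\varrho^2}+2C_0E\varrho\le1-\cL\varrho^2/2+2C_0E\varrho .\qedhere
\]
\end{proof}

To verify \eqref{concave} we use Taylor's formula. Suppose that, up to a harmonic function of $z$, $\Psi$ has third derivatives bounded by $K\cL$ on a fixed disc, and that $\Delta_z\Psi(0)\le-8\cL$. Then \eqref{concave} holds with a radius $\varrho_0$ depending only on $K$ and on that disc.

\subsection{Bounded values of $\tau/\lambda$}

Let $\xi'$ denote the first $n-1$ components of $\xi$. At a pair of nonzero null vectors with $\lambda>0$, the differentials of $\zeta_1\cdot\zeta_1$, $\zeta_2\cdot\zeta_2$ and $\xi'$ are independent. Indeed, a nontrivial relation would read $\alpha_1\zeta_1=\alpha_2\zeta_2=w\ne0$ with $w_n=0$, which forces $\lambda=0$. So $\cM$ is a union of complex manifolds $\{\xi'=\text{const}\}$, with tangent spaces
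\[
T=\{(\dot\zeta_1,\dot\zeta_2):\ \zeta_1\cdot\dot\zeta_1=\zeta_2\cdot\dot\zeta_2=0,\ (\dot\zeta_1+\dot\zeta_2)'=0\}.
\]
One of the $\zeta_j$ vanishes exactly when $p/\lambda=\pm e_n/2$. We put $\mathcal X=\R^n\setminus\{\pm e_n/2\}$.

\begin{lem}\label{nonchar}
Let a pair of null vectors with $\Re\xi=-e_n$ have $p=x\in\mathcal X$, and let $\nu\in\R^n$ be a unit vector. If the differential of $\nu\cdot p/\lambda$ vanishes on $T$, then $\nu=\pm e_n$ and $x_n=0$.
\end{lem}

\begin{proof}
Put $\kappa=\nu\cdot x$. The differential is the real part of the complex linear form
\[
\tfrac12\nu\cdot(\dot\zeta_1-\dot\zeta_2)+\kappa\,e_n\cdot(\dot\zeta_1+\dot\zeta_2).
\]
If it vanishes on $T$, the form is a combination of the equations of $T$. So there is $w\in\C^n$ with $w_n=\kappa$ such that $w+\nu/2\in\C\zeta_1$ and $w-\nu/2\in\C\zeta_2$. Both vectors are null, which gives $w\cdot\nu=0$ and $w\cdot w=-1/4$. In particular they are nonzero, and
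\[
\zeta_1=\beta_1(w+\nu/2),\qquad\zeta_2=\beta_2(w-\nu/2).
\]
Write $w=w^1+iw^2$. The real vectors $\nu,w^1,w^2$ are mutually orthogonal, $w^2\ne0$, $w^1_n=\kappa$ and $w^2_n=0$. With $\beta=\beta_1+\beta_2$, we have
\begin{equation}\label{relation}
-e_n=(\Re\beta)w^1-(\Im\beta)w^2+\tfrac12\Re(\beta_1-\beta_2)\nu,\qquad\kappa=\tfrac14\Re\beta .
\end{equation}
Multiplying the first identity by $w^1$ gives $-\kappa=4\kappa|w^1|^2$, so $\kappa=\Re\beta=0$. Multiplying it by $w^2$ gives $\Im\beta=0$. Thus $\nu=\pm e_n$ by \eqref{relation}, and $x_n=\pm\kappa=0$.
\end{proof}

The next proof combines Hopf's boundary point argument with a relaxed limit in the manner of \cite{BP}.

\begin{lem}\label{compact}
For each compact set $K\subset\mathcal X$ there are $C,c>0$ such that $|F|\le Ce^{-c\lambda}$ for all $F\in\cF$ and all pairs with $p/\lambda\in K$.
\end{lem}

\begin{proof}
Let $Z$ be the set of $x\in\mathcal X$ for which there are $F_k\in\cF$, $\lambda_k\to\infty$ and $p_k$ with
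\[
p_k/\lambda_k\to x,\qquad\lambda_k^{-1}\log F_k^*(\lambda_k,p_k)\to0 .
\]
It is closed in $\mathcal X$, and by (b) it misses a neighbourhood of $0$. By (a), the lemma holds for every compact set disjoint from $Z$. So we must show that $Z$ is empty.

We claim that if an open ball $B(y,r)$ misses $Z$ and $x\in Z\cap\p B(y,r)$, then $x_n=0$ and $x-y$ is parallel to $e_n$. Suppose not, and put
\[
\phi(\lambda,p)=|p/\lambda-y|^2-r^2 .
\]
Let $U$ be the closed ball of small radius $\varrho$ about $(1,x)$ in the space of $(\lambda,p)$. In this proof we consider pairs of null vectors of any nonzero length. By Lemma \ref{nonchar}, the implicit function theorem and compactness, each pair over $U$ is the centre of a holomorphic disc with $\xi'$ constant on which $|\nabla_z\phi(0)|\ge c'>0$. The radii of these discs, the bounds for their derivatives, and $c'$ can be chosen independently of the pair and of small $\varrho$. Let
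\[
\Psi_0=1-e^{-\Lambda\phi}+|(\lambda,p)-(1,x)|^2 .
\]
We have $\Delta_z(1-e^{-\Lambda\phi})=\Lambda e^{-\Lambda\phi}(\Delta_z\phi-\Lambda|\nabla_z\phi|^2)$. Choosing first $\Lambda$ large and then $\varrho$ small, we get $\Delta_z\Psi_0(0)\le-1$ on all these discs.

Let $F_k,\lambda_k,p_k$ be the sequences that put $x$ in $Z$. For $\varepsilon>0$, consider on the compact set of pairs over $U$ the function
\[
\Theta_k=\lambda_k^{-1}\log|F_k(\lambda_k\zeta_1,\lambda_k\zeta_2)|-\varepsilon\Psi_0(\lambda,p).
\]
Since $\Psi_0(1,x)=0$, its maximum is at least $-o(1)$. Now look at the part of $U$ at distance at least $\varrho/2$ from its centre. Choose $s>0$ so small that $\Psi_0\ge\varrho^2/8$ at the points of this part where $\phi\ge-s$. There $\Theta_k\le o(1)-\varepsilon\varrho^2/8$ by (a). Where $\phi\le-s$, the point $p/\lambda$ stays in a compact set disjoint from $Z$, so the first term of $\Theta_k$ is eventually below a negative constant. We fix $\varepsilon$ so small that the same is true of $\Theta_k$.

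For large $k$, then, $\Theta_k$ attains its maximum over a point within $\varrho/2$ of $(1,x)$. Take the disc centred at a maximizing pair, restrict it to a fixed radius so that it stays over $U$, and dilate it by $\lambda_k$. Lemma \ref{disc} applies to the weight $\varepsilon\lambda_k\Psi_0(\cdot/\lambda_k)$, with $\cL=\varepsilon\lambda_k/8$ and with $E$ and $\varrho_0$ independent of $k$. This is impossible for large $k$, and the claim is proved.

The two open sets $\mathcal X\cap\{\pm x_n>0\}$ are connected, and neither is contained in $Z$. If one of them met $Z$, it would contain a point of $Z$ touched by a ball that misses $Z$, contrary to the claim. So $Z\subset\{x_n=0\}$. If $Z$ were not empty, its point nearest to $0$ would be touched by such a ball with $x-y$ orthogonal to $e_n$. This also contradicts the claim.
\end{proof}

\subsection{Large values of $\tau/\lambda$}

Here we use two explicit families of discs. We write $\lambda(z),\tau(z)$ for the values along a disc, and $\lambda,\tau$ for those at its centre.

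\begin{lem}\label{fardiscs}
Let a pair in $\cM$ have $\lambda\ge1$, and suppose that $\epsilon=(\lambda/\tau)^{1/2}$ is smaller than a dimensional constant. Then the pair is the centre of a holomorphic disc $|z|\le1/2$ in $\cM$ on which $\cE(\zeta_1)+\cE(\zeta_2)\le C\epsilon$ and one of the following holds:
\begin{enumerate}
\item[(1)] $\lambda(z)=\lambda$ and $\log\tau(z)=\log\tau+\Re z+O(\epsilon)$;
\item[(2)] $\lambda(z)=\lambda(1+\Re z)$ and $\log\tau(z)=\log\tau+O(\epsilon)$.
\end{enumerate}
The errors are measured in $C^3$, and the constants depend only on $n$.
\end{lem}

\begin{proof}
Both $|\zeta_j|$ are comparable to $\tau$. Suppose first that $|\xi|\le\epsilon\tau$. After a real rotation, $\zeta_1=s_0^2(1,i,0,\dots,0)$ with $s_0>0$. The quadratic map
\[
H(s,t)=\big(s^2-t\cdot t,\ i(s^2+t\cdot t),\ 2st\big),\qquad(s,t)\in\C\times\C^{n-2},
\]
parametrizes the null cone biholomorphically near $\zeta_1=H(s_0,0)$. Since $-\zeta_2=\zeta_1-\xi$, we can write
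\[
\zeta_1=H(\psi_++\psi_-),\qquad\zeta_2=-H(\psi_+-\psi_-),\qquad|\psi_-|\le C|\xi|\tau^{-1/2}.
\]
Replace $\psi_\pm$ by $e^{\pm z/2}\psi_\pm$. The sum $\zeta_1+\zeta_2$ is bilinear in $(\psi_+,\psi_-)$, so it does not change, and
\[
\zeta_{1,2}(z)=\xi/2\pm\big(e^zH(\psi_+)+e^{-z}H(\psi_-)\big),\qquad|H(\psi_-)|\le C\epsilon^2\tau .
\]
As $H(\psi_+)$ is null, $|\Re(e^zH(\psi_+))|=e^{\Re z}|\Re H(\psi_+)|$. This gives (1). Moreover $|\dot\zeta_j-\zeta_j|\le C\epsilon\tau$ and $1\le\epsilon\tau$, so $\cE(\zeta_j)\le C\epsilon$.

Suppose next that $|\xi|\ge\epsilon\tau=\lambda/\epsilon$. Then $\xi$ is nearly imaginary, and $|\xi\cdot\xi|\ge|\xi|^2/2$. For $|z|\le1$ let
\[
\xi_z=\xi-\lambda ze_n,\qquad r(z)=\Big(\frac{\xi_z\cdot\xi_z}{\xi\cdot\xi}\Big)^{1/2},\quad r(0)=1 .
\]
Let $R_y$ be the complex reflection $x\mapsto x-2(x\cdot y)y/(y\cdot y)$. The matrix
\[
A(z)=r(z)R_{\xi+\xi_z/r(z)}R_\xi
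\]
is holomorphic in $z$, preserves the null cone, and sends $\xi$ to $\xi_z$. It satisfies $A(0)=I$ and $|A(z)-I|\le C\lambda/|\xi|\le C\epsilon$. The disc $\zeta_j(z)=A(z)\zeta_j$ satisfies (2), and $|\dot\zeta_j|\le C\epsilon|\zeta_j|$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{decay}]
Let $R\ge4$ be a large dimensional constant. By Lemma \ref{compact} there is $c_1\in(0,1]$ with
\begin{equation}\label{shell}
|F|\le Ce^{-2c_1\lambda}\qquad\text{for }R\lambda/4\le\tau\le R\lambda .
\end{equation}
For large $\lambda_0$ and small $\delta>0$, consider the weight
\[
\Psi=-c_1\lambda-c_1\lambda^{3/2}\tau^{-1/2}+(\delta\lambda+2)\log\tau
\]
on the region $\{\lambda\ge\lambda_0/2,\ \tau\ge R\lambda/4\}$. By (a), $|F|e^{-\Psi}$ tends to zero there as $\tau\to\infty$. So it attains its maximum $M$, which we may assume positive.

Suppose that the maximum is attained at a pair with $\lambda\ge\lambda_0$ and $\tau\ge R\lambda$. The disc of Lemma \ref{fardiscs} stays in the region. Along it, $\Psi$ is the sum of a harmonic function and
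\[
c_1\lambda\epsilon\Big(\phi(z)+O\Big(\epsilon+\frac\delta{c_1}+\frac1{c_1\lambda}\Big)\Big),
\]
with the error in $C^3$. Here $\phi=-e^{-\Re z/2}$ in case (1), and $\phi=-(1+\Re z)^{3/2}$ in case (2). In both cases $\Delta\phi(0)\le-1/4$. The error is as small as we please if we choose first $R$, and then $\lambda_0$ and $1/\delta$, large enough. Thus \eqref{concave} holds with $\cL=c_1\lambda\epsilon/64$ and a fixed $\varrho_0$. Since $\epsilon\le1$, Lemma \ref{disc} gives
\[
\epsilon\min\big\{c_1\lambda\varrho_0/64,\ (c_1\lambda/64)^{1/2}\big\}\le CC_0\epsilon .
\]
This is false if $\lambda_0$ is large, independently of $\delta$.

Hence the maximum is attained where $\lambda\le\lambda_0$ or $\tau\le R\lambda$. Throughout the region, $\Psi\ge-2c_1\lambda+2\log\tau$. So (a) in the first case, and \eqref{shell} in the second, bound $M$ independently of $\delta$ and $F$. Letting $\delta\to0$ proves the estimate for $\lambda\ge\lambda_0$. For $1\le\lambda\le\lambda_0$ it follows from (a).
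\end{proof}

\section{Proof of Theorem \ref{local}}\label{prooflocal}

\subsection{Normalization}

Choose coordinates with $x_0=0$ and $B(re_n,r)\subset\mathbf B$ for all small $r$. The hypothesis \eqref{cross} persists when $\mathbf B$ is replaced by this smaller ball. Let $\DD=\overline{B(e_n,1)}$. The M\"obius map
\[
\Theta(y)=r\Big(e_n+\frac{y-e_n}{|y-e_n|^2}\Big)
\]
fixes $0$ and sends the complement of $\DD$ into $B(re_n,r)$. With $h=|\det\Theta'|^{1/n}$, define $\mathcal Ku=h^{(n-2)/2}u\circ\Theta$ and $P^\Theta\mathcal Ku=h^2\mathcal K(Pu)$. By the conformal covariance of the Laplacian, $P_j^\Theta$ has the same form as $P_j$. Its lower order coefficients are $O(r)$ in $C^{N+1}(B(0,3/4))$. Moreover
\[
\int(P^\Theta\mathcal Ku)\,\mathcal Kw\,dy=\int(Pu)w\,dx
\]
for compactly supported $w$. So the transformation respects transposes, conjugations by functions, and \eqref{cross}.

We may therefore assume that $P_1,P_2$ have small coefficients in $B(0,3/4)$, that they agree outside $\DD$, and that \eqref{cross} holds with $K'=\supp\nabla\chi\cap\DD$. Fix $\chi_0\in C_0^\infty(B(0,3/4))$ equal to $1$ on $B(0,1/2)$, and put
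\[
P_j^0=-\Delta+\chi_0(B_j\cdot\nabla+q_j),\qquad B=\chi_0(B_2-B_1),\qquad q=\chi_0(q_2-q_1).
\]
Both $B$ and $q$ are supported in $\DD$. We fix $r$ so small that Proposition \ref{propcgo} applies to $P_1^0$ and to $(P_2^0)^t$. Let $u_1(\zeta)$ and $u_2(\zeta)$ be the corresponding solutions, and define
\begin{equation}\label{defF}
F(\zeta_1,\zeta_2)=\int\big(B\cdot\nabla u_1(\zeta_1)+q\,u_1(\zeta_1)\big)\,u_2(\zeta_2)\,dx .
\end{equation}

\subsection{Exponential decay of $F$}

Let $e$ be a unit vector with $|e-e_n|\le10^{-3}$, and put $s_e=1-e\cdot e_n$. Then $e\cdot x\ge-s_e$ on $\DD$. Consider the pairs with $\Re\xi=-\lambda e$, and on them the function
\[
F_e=e^{s_e\,e\cdot\xi}F,\qquad|F_e|=e^{-s_e\lambda}|F| .
\]
We claim that, after a rotation taking $e$ to $e_n$, these functions belong to one class $\cF$.

Property (a) follows from Proposition \ref{propcgo}(i), since $H^N(\BB)\subset C^1(\overline\BB)$. Property (c) follows from Proposition \ref{propcgo}(ii). Here we use that \eqref{defF} is a fixed bounded bilinear form applied to $u_1(\zeta_1)$ and $u_2(\zeta_2)$, and that the factor $e^{s_ee\cdot\xi}$ is holomorphic, with modulus depending only on $\lambda$.

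To prove (b), choose $\chi$ equal to $1$ near $\DD\cap\overline{B(0,1/4)}$ and supported in $B(0,1/2)\cap\{x_n>-1/200\}$. On $\DD$ we have $x_n\ge|x|^2/2$. So $x_n\ge1/32$ on $K'$, and wherever $\chi\ne1$ in $\DD$. If $\tau\le10^{-3}\lambda$, then
\[
|u_j|+|\nabla u_j|\le C\lambda\exp\Big(-\frac{\lambda x_n}2+\frac{\lambda}{500}\Big)\quad\text{in }\BB .
\]
Insert $1=\chi^2+(1-\chi^2)$ in \eqref{defF}. The first part is the integral in \eqref{cross}, and is at most
\[
C\lambda^2\exp\Big(\lambda\Big(-\frac1{64}+\frac1{400}+\frac1{250}\Big)\Big).
\]
The second is at most $C\lambda^2\exp(\lambda(-\frac1{32}+\frac1{250}))$. Both exponents are negative, and (b) follows.

Proposition \ref{decay} now gives a constant $c_1>0$ independent of $e$. From here on we take $e$ so close to $e_n$ that $s_e\le c_1/100$. Let $\theta_1,\theta_2$ be orthonormal vectors orthogonal to $e$, let $\theta=\theta_1+i\theta_2$, and for large $\lambda$ put
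\[
\zeta_{1,2}=-\frac\lambda2e\pm\Big(\tau\theta_1+i\sqrt{\tau^2+\lambda^2/4}\;\theta_2\Big),\qquad\tau=e^{c_1\lambda/8}.
\]
For this pair,
\begin{equation}\label{small}
|F|\le C\tau^2e^{-(c_1-s_e)\lambda}\le Ce^{-c_1\lambda/2}.
\end{equation}
By Proposition \ref{propcgo}(iii), $\mu_j=e^{\Phi_j}+O((\lambda/\tau)^{1/2})$. The sum $\Phi=\Phi_1+\Phi_2$ is the solution of $2\theta\cdot\nabla\Phi=-\theta\cdot B$ that decays in the planes parallel to $\theta_1,\theta_2$. Note that
\begin{equation}\label{error}
(\lambda/\tau)^{1/2}e^{s_e\lambda}\le Ce^{-c_2\lambda},\qquad c_2=c_1/32 .
\end{equation}

\subsection{Recovery of the coefficients}

We use two elementary facts.

First, if $g\in C_0(\R)$ and $\int e^{-\lambda s}g(s)\,ds=O(e^{-c\lambda})$ as $\lambda\to+\infty$, then $g=0$ for $s<c$. Indeed, $\int_{s<c}e^{\lambda(c-s)}g\,ds$ is entire of exponential type, and is bounded on the left half plane and on the positive axis. By the Phragm\'en--Lindel\"of and Liouville theorems it is a constant, and this constant is zero.

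Second, suppose that $f\in C_0(\R^n)$ has zero integral over the hyperplanes $\{e\cdot x=s\}$ for all $s<c$ and all unit $e$ near $e_n$. Then $f=0$ for $x_n<c$; compare \cite{St}. To see this, let $\phi\in C^\infty(\R)$ vanish on $[c',\infty)$ for some $c'<c$. Then $\int f\phi(e\cdot x)\,dx=0$ for all vectors $e$ near $e_n$. Differentiating in $e$ gives $\int fx^\beta\phi^{(|\beta|)}(x_n)\,dx=0$ for every $\beta$. Now $\phi^{(|\beta|)}$ is an arbitrary function of the same kind as $\phi$. So all moments of $f$ vanish on each hyperplane $x_n=s<c$.

Dividing \eqref{defF} by $\tau$ and using \eqref{small} and \eqref{error}, we obtain
\[
\int e^{-\lambda e\cdot x}\,\theta\cdot B\,e^\Phi\,dx=O(e^{-c_2\lambda}).
\]
The factor $e^\Phi$ can be dropped, as observed by Eskin and Ralston \cite{ER}. On each plane parallel to $\theta_1,\theta_2$, the function $e\cdot x$ is constant and
\[
\theta\cdot B\,(e^\Phi-1)=-2\theta\cdot\nabla(e^\Phi-1-\Phi).
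\]
The right side has integral zero over the plane, because $e^\Phi-1-\Phi=O(|x|^{-2})$ there.

By the first fact, $\theta\cdot B$ has zero integral over $\{e\cdot x=s\}$ for $s<c_2$. The vectors $\theta$ span the complexification of $e^\perp$. So the same is true of $e^jB^k-e^kB^j$, where upper indices denote components. For $\phi$ vanishing on $[c',\infty)$, $c'<c_2$, it follows that
\[
\int(\p_jB^k-\p_kB^j)\phi(e\cdot x)\,dx=-\int(e^jB^k-e^kB^j)\phi'(e\cdot x)\,dx=0 .
\]
By the second fact, $B$ is curl free near $0$. Thus $B_2-B_1=-2\nabla\varphi$ near $0$, and the same holds in the original coordinates. Since $B_1=B_2$ on $\mathbf B$, we can take $\varphi=0$ on $\mathbf B$ near $x_0$.

Shrink $V$ and $\mathbf B$, and replace $P_2$ by $P_2'=e^\varphi P_2e^{-\varphi}$. This operator has first order coefficient $B_1$, and it still satisfies \eqref{cross}. Indeed, if $(P_2')^tu_2'=0$, then $u_2=e^\varphi u_2'$ solves $P_2^tu_2=0$, and
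\[
\int\chi^2(P_2'u_1)u_2'\,dx-\int\chi^2(P_2u_1)u_2\,dx=\int(e^{-\varphi}-1)u_1\,[P_2^t,\chi^2]u_2\,dx .
\]
The last integrand vanishes outside $K'$.

We repeat the whole argument for $P_1$ and $P_2'$, with a smaller $r$. Now $B=0$ and $\Phi=0$, so \eqref{small} and \eqref{error} give $\int e^{-\lambda e\cdot x}q\,dx=O(e^{-c_2\lambda})$, with a new $c_2>0$. By the two facts above, $q=0$ near $0$. Hence $P_2'=P_1$ near $x_0$, and Theorem \ref{local} is proved. \qed

\section{Proofs of Theorems \ref{main}, \ref{calderon} and \ref{fewer}}\label{global}

We prove Theorem \ref{main} for a general set $Y$, and list the changes for the other two theorems at the end. Write $L_\omega=-\nabla\cdot\gamma\nabla+b\cdot\nabla+d$, where
\begin{equation}\label{coeff}
\begin{gathered}
b=-2i\omega\gamma X,\qquad d=-\gamma(\omega^2m+2i\omega a_\omega),\\
\gamma=1/\rho,\qquad X=v/c^2,\qquad m=1/c^2,\qquad a_\omega=\alpha/c .
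\end{gathered}
\end{equation}
The frequency always ranges over $\omega_1,\omega_2,\omega_3$. We often omit it, and write $L_j,\cB_j$ for the two fluids. It suffices to prove that $\gamma,b,d$ agree at these frequencies. For then $\rho$, $c$ and $v$ agree, and so do the functions $\alpha_{0,j}\omega^{\sigma_j}$ of $\omega$, since they agree at more than one frequency.

\subsection{From the measurements to a local estimate}

Let $\Sigma$ be the union of the two exceptional sets of Definition \ref{defps}. It has measure zero, and removing it does not disconnect a connected open subset of $Y$. Choose a small cylinder $V_0\Subset Y\setminus\Sigma$ about a point of $\Gamma$, such that $\overline{V_0}\cap\p\Omega\subset\Gamma$ and $\p\Omega$ cuts $V_0$ along a Lipschitz graph. Put
\[
O_0=V_0\setminus\overline\Omega,\qquad\tilde\Omega=\Omega\cup V_0,\qquad\tilde Y=(Y\cap\Omega)\cup V_0 .
\]
Extend both operators to $\tilde\Omega$ by setting them equal to $-\Delta+t$ on $O_0$. The extended coefficients are piecewise smooth in the connected set $\tilde Y$. Here we use that $\rho$ has a positive lower bound, so that at points of $\p\Omega\cap Y\setminus\Sigma$ the graph in Definition \ref{defps} is $\p\Omega$ itself.

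For large $t$ the operators $L_j:H^1_0(\tilde\Omega)\to H^{-1}(\tilde\Omega)$ are invertible. Otherwise there would be null solutions $u_t$ of unit $L^2$ norm for a sequence $t\to\infty$. They would satisfy $\|\nabla u_t\|_{L^2}^2+t\|u_t\|^2_{L^2(O_0)}\le C$. A weak limit would be a nonzero solution in $H^1_0(\Omega)$, contrary to Assumption A. We fix such a $t$ and put $G_j=L_j^{-1}$.

Let $f\in C_0^\infty(O_0)$. The trace of $G_1f$ on $\p\Omega$ is supported in $\Gamma$. Replace $G_1f$ inside $\Omega$ by the solution for the second fluid with the same trace. Since the maps $\Lambda^\Gamma_\omega$ agree, the resulting function solves $L_2u=f$. Thus $G_1f=G_2f$ on $O_0$.

Consider the set of points of $\tilde Y$ near which the coefficients of $L_1$ and $L_2$ agree a.e., at all three frequencies. Let $O$ be its component containing $O_0$.

\begin{lem}\label{green}
For every $f\in C_0^\infty(O)$ we have $G_1f=G_2f$ on $O$.
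\end{lem}

\begin{proof}
We first show that an $H^1$ solution $w$ of $L_1w=0$, or of $L_1^tw=0$, in $O$ vanishes if it vanishes on $O_0$. The set of points of $O\setminus\Sigma$ near which $w=0$ is open. At a limit point of this set in $O\setminus\Sigma$, take $V^\pm$ as in Definition \ref{defps}. Then $w$ vanishes on an open subset of one side, say $V^+$. By unique continuation for smooth coefficients \cite[Section 17.2]{Ho}, it vanishes on $V^+$. It therefore solves, in all of $V$, the smooth equation that it solves in $V^-$. So $w=0$ in $V$. Since $O\setminus\Sigma$ is connected, $w=0$ in $O$.

Apply this to $(G_1-G_2)g$ with $g\in C_0^\infty(O_0)$, to see that it vanishes on $O$. By duality, $(G_1^t-G_2^t)f$ vanishes on $O_0$ for $f\in C_0^\infty(O)$, and hence on $O$. A second use of duality proves the lemma.
\end{proof}

\begin{lem}\label{localize}
Let $V\Subset\tilde\Omega$ be open, and let $D\subset V$ be relatively closed with $V\setminus D\subset O$. Suppose that, a.e.\ on $D$, the coefficients of $L_j$ agree with those of an operator $\hat L_j$ with smooth coefficients in $V$. Let $\chi\in C_0^\infty(V)$ and $K'=D\cap\supp\nabla\chi$. If $u_1,u_2$ are smooth near $\supp\chi$, and $\hat L_1u_1=\hat L_2^tu_2=0$ on $D\cap\supp\chi$, then
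\begin{equation}\label{cross2}
|(\cB_2-\cB_1)(\chi u_1,\chi u_2)|\le C\big(\|u_1\|_{C^1(K')}\|\chi u_2\|_{H^1}+\|\chi u_1\|_{H^1}\|u_2\|_{C^1(K')}\big).
\end{equation}
The integrand on the left vanishes a.e.\ outside $D$, and $C$ is independent of $u_1,u_2$.
\end{lem}

\begin{proof}
With $f_1=L_1(\chi u_1)$ and $f_2=L_2^t(\chi u_2)$ in $H^{-1}(\tilde\Omega)$, we have
\[
(\cB_2-\cB_1)(\chi u_1,\chi u_2)=\langle f_2,(G_1-G_2)f_1\rangle .
\]
Let $\cN=\{w\in H_0^1(\tilde\Omega):w=0\text{ a.e.\ on }O\}$. Its annihilator $\cN^\perp$ is the closure of $C_0^\infty(O)$ in $H^{-1}(\tilde\Omega)$. By Lemma \ref{green}, $\langle g_2,(G_1-G_2)g_1\rangle=0$ for $g_1,g_2\in\cN^\perp$.

If $w\in\cN$, then $w$ and $\nabla w$ vanish a.e.\ on $V\setminus D$. Therefore
\[
\langle f_1,w\rangle=\int_D\hat L_1(\chi u_1)\,w\,dx=\int_{K'}\big([\hat L_1,\chi]u_1\big)\,w\,dx ,
\]
and likewise for $f_2$. By the Hahn--Banach theorem, $f_j=g_j+h_j$ with $g_j\in\cN^\perp$ and
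\[
\|h_j\|_{H^{-1}}\le\min\{\|f_j\|_{H^{-1}},\ C\|u_j\|_{C^1(K')}\}.
\]
Expanding the pairing, and using $\|f_j\|_{H^{-1}}\le C\|\chi u_j\|_{H^1}$, gives \eqref{cross2}.
\end{proof}

\subsection{Removal of the gauge}

We separate the frequencies as in \cite{AN,Liu}. The appendix needs a uniform version of their linear independence argument.

\begin{lem}\label{three}
If $\sigma_1,\sigma_2$ range over a compact subset of $\R\setminus\{0\}$, then for all real $y,y_1,y_2$,
\[
|y|\le C\max_{l=1,2,3}\big|y+y_1\omega_l^{\sigma_1}+y_2\omega_l^{\sigma_2}\big| .
\]
\end{lem}

\begin{proof}
The expression is a combination of $1$, $\omega^{\sigma_1}$ and $(\omega^{\sigma_1}-\omega^{\sigma_2})/(\sigma_1-\sigma_2)$, in which $1$ has coefficient $y$. For $\sigma_1=\sigma_2$ the last function is $\omega^{\sigma_1}\log\omega$. By Rolle's theorem in the variable $\log\omega$, a nontrivial combination has at most two positive zeros. So the $3\times3$ matrix of values at the $\omega_l$ is invertible. It is continuous in $(\sigma_1,\sigma_2)$, and the estimate follows.
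\end{proof}

\begin{lem}\label{step}
In the setting of Lemma \ref{localize}, suppose that $\hat L_1=\hat L_2$ on $V\setminus D$, and that their coefficients have the form \eqref{coeff} with $\gamma>0$ and $a_\omega=y\omega^\sigma$, $\sigma\ne0$, at each point. If $\mathbf B\subset V\setminus D$ is an open ball and $x_0\in V\cap\p\mathbf B$, then $\hat L_1=\hat L_2$ near $x_0$.
\end{lem}

\begin{proof}
Put $P_j=\gamma_j^{-1}\hat L_j$. If $\hat L_1u_1=\hat L_2^tu_2=0$, then $P_1u_1=0$ and $P_2^t(\gamma_2u_2)=0$. Moreover,
\[
(\cB_2-\cB_1)(\chi u_1,\chi u_2)=\int\chi^2(P_2u_1)\gamma_2u_2\,dx+\int_{K'}\big([\hat L_2-\hat L_1,\chi]u_1\big)\chi u_2\,dx .
\]
So \eqref{cross2} implies \eqref{cross}. By Theorem \ref{local}, $P_2=e^{-\varphi}P_1e^\varphi$ near $x_0$, where $\varphi$ depends on $\omega$ and vanishes on $\mathbf B$.

With $\ell=-\log\gamma$, the operator $P$ has $B=\nabla\ell-2i\omega X$ and $q=-\omega^2m-2i\omega a_\omega$. Conjugation changes $B$ by $-2\nabla\varphi$. It does not change
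\begin{align*}
q-\tfrac12\nabla\cdot B+\tfrac14B\cdot B=\big(&-\tfrac12\Delta\ell+\tfrac14\nabla\ell\cdot\nabla\ell\big)-\omega^2(m+|X|^2)\\
&+i\omega(\nabla\cdot X-\nabla\ell\cdot X-2a_\omega).
\end{align*}
The real parts at two frequencies show that the first two brackets are the same for $j=1,2$. The first gives
\[
\Delta(\ell_1-\ell_2)=\tfrac12\nabla(\ell_1+\ell_2)\cdot\nabla(\ell_1-\ell_2).
\]
As $\ell_1=\ell_2$ on $\mathbf B$, unique continuation yields $\ell_1=\ell_2=\ell$ near $x_0$.

The imaginary parts and Lemma \ref{three} show that $\nabla\cdot X-\nabla\ell\cdot X$ is the same for $j=1,2$, and hence so is $a_\omega$. Now $X_2-X_1=\nabla\psi$, where $\psi=\Im\varphi/\omega$. This function solves $\Delta\psi=\nabla\ell\cdot\nabla\psi$ and vanishes on $\mathbf B$, so it vanishes near $x_0$. Thus $X_1=X_2$, and the second bracket gives $m_1=m_2$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

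It suffices to show that $\tilde Y\setminus\Sigma\subset O$. Suppose not. Since $\tilde Y\setminus\Sigma$ is connected, the set
\[
J=(\p O\cap\tilde Y)\setminus\Sigma
\]
is nonempty. Let $Y_j$ be the open set of points of $\Omega$ near which fluid $j$ is smooth.

\emph{Step 1: $J$ does not meet $Y_1\cap Y_2$.} If it did, we could centre a ball at a point of $O$ very close to a point of $J\cap Y_1\cap Y_2$, and enlarge it until it reaches $\p O$. This gives a ball $\mathbf B\subset O$ with $\overline{\mathbf B}\subset Y_1\cap Y_2\cap\tilde Y$ and a point $x_0\in\p\mathbf B\cap\p O$. Apply Lemma \ref{step} in a neighbourhood $V$ of $\overline{\mathbf B}$, with $D=V\setminus\mathbf B$ and $\hat L_j=L_j$. It gives $x_0\in O$, a contradiction.

\emph{Step 2: choice of an interface.} We find a cylinder $V\Subset\tilde Y$, cut by a Lipschitz graph $S$, such that
\begin{equation}\label{side}
V^+=V\cap O,\qquad V^-=V\setminus\overline O,
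\end{equation}
and both fluids agree on $V^-$ with functions in $C^\infty(V)$.

Suppose first that some $x\in J$ lies in $Y_2$. Let $S$ be the graph of the first fluid through $x$, in a small cylinder $V\subset Y_2\setminus\Sigma$. By Step 1, $\p O\cap V\subset S$. So each of $V^\pm$ is either contained in $O$ or disjoint from it. At least one is contained in $O$, because $x\in\p O$. They cannot both be, since then the coefficients would agree a.e.\ in $V$ and $x$ would lie in $O$. This gives \eqref{side}. The case where $J$ meets $Y_1$ is symmetric.

In the remaining case $J$ meets neither $Y_1$ nor $Y_2$. Near any $x\in J$, the set $\p O$ is then contained in each of the two graphs through $x$. The argument just given yields \eqref{side} for both graphs. So their sides coincide near $x$, and we take either one as $S$.

\emph{Step 3: crossing the interface.} Let $D=V^-\cup S$. Let $\hat L_j$ be the operator given by the smooth extension of fluid $j$ from $V^-$. We shrink $V$ so that these extensions are again fluids. By Lemma \ref{localize} and Corollary \ref{flat} below, the coefficients of $\hat L_2-\hat L_1$ vanish to infinite order on $S$. We may therefore redefine $\hat L_2$ to be $\hat L_1$ on $V^+$, and its coefficients remain smooth.

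Choose a ball $\mathbf B\subset V^+$ that touches $S$ at a point $x_0\in V$. By Lemma \ref{step}, the coefficients of $L_1$ and $L_2$ agree in $V^-$ near $x_0$. They also agree on $V^+\subset O$. Hence $x_0\in O$, which contradicts \eqref{side}. \qed

\subsection{Proofs of Theorems \ref{calderon} and \ref{fewer}}

The number of frequencies was used only in Lemma \ref{step} and in Corollary \ref{flat}.

For Theorem \ref{calderon} we have $b=d=0$ in $\Omega$, and Assumption A holds by coercivity. In Lemma \ref{step}, only the bracket containing $\ell$ is present, with the principal branch of the logarithm. It gives $\ell_1=\ell_2$ as before. In Corollary \ref{flat}, the relation \eqref{jet} states directly that the next normal derivative of $\gamma_2-\gamma_1$ vanishes. Neither argument needs $\gamma$ to be real.

If $\alpha_1=\alpha_2=0$, then $a_\omega=0$. Lemma \ref{three} is not needed, and two frequencies separate the real parts. If also $\rho_1=\rho_2$, we use the same extension of the density for both fluids. The terms involving only $\gamma$ then cancel, and one frequency is enough. This proves Theorem \ref{fewer}. \qed

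\appendix
\section{Boundary reconstruction on a Lipschitz interface}\label{boundary}

We adapt the induction of Kohn and Vogelius \cite{KV1}, using solutions that concentrate near a boundary point as in \cite{Is,Al}. The setting is that of Lemma \ref{localize}, with $V$ cut by a Lipschitz graph $S$ and $D=V^-\cup S$. We write $[\gamma],[b],[d]$ for the coefficients of $\hat L_2$ minus those of $\hat L_1$.

\begin{prop}\label{propjet}
Let $k\ge0$. Suppose that the derivatives of $[\gamma]$, $[b]$, $[d]$ of orders less than $k$, $k-1$, $k-2$, respectively, vanish on $S$. Let $S$ have a tangent plane at $x_0$, with unit normal $\nu$ pointing into $D$. Put
\[
\gamma_*=\p_\nu^k[\gamma](x_0),\qquad b_*=\p_\nu^{k-1}[b](x_0),\qquad d_*=\p_\nu^{k-2}[d](x_0),
\]
where a derivative of negative order means zero. Then $b_*$ is parallel to $\nu$, and
\begin{equation}\label{jet}
\gamma_*-b_*\cdot\nu+2d_*=0 .
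\end{equation}
\end{prop}

\begin{proof}
Take $x_0=0$ and $\nu=e_n$. A smooth function vanishing on $S$ has normal gradient at $0$. So the Taylor polynomial of degree $k$ of $[\gamma]$ is $\gamma_*x_n^k/k!$, and similarly for $[b]$ and $[d]$ in degrees $k-1$ and $k-2$.

On a small ball about $0$, the operators $\gamma_1^{-1}\hat L_1$ and $\gamma_2^{-1}\hat L_2^t$ have fundamental solutions $E_j(x,y)$. These are kernels of classical pseudodifferential operators with principal symbol $|\xi|^{-2}$. Hence
\[
|\p_x^\alpha\p_y^\beta E_j(x,y)|\le C|x-y|^{2-n-|\alpha|-|\beta|},
\]
and $E_j$ differs from the Newtonian kernel $E_0$ by the kernel of an operator of order $-3$; see \cite[Section 18.1]{Ho} and \cite[Chapter VI]{Ste}. Let $M=k+n$, and let $f_j=\Delta_{x'}^Mf_j^0$ with $f_j^0\in C_0^\infty(\{x_n<0\})$. Define
\[
u_j^r(x)=r^{-2}\int E_j(x,y)f_j(y/r)\,dy,\qquad U_j^r(x)=u_j^r(rx).
\]
For small $r$ the sources lie in $V^+$, so the $u_j^r$ solve the required equations on $D$ near $0$. Integration by parts gives
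\[
|U_j^r(x)|+\langle x\rangle|\nabla U_j^r(x)|\le C\langle x\rangle^{2-n-2M}.
\]
As $r\to0$, $U_j^r$ converges to $h_j=E_0*f_j$ in $C^1_{\rm loc}$.

Fix $\chi$ supported in the small ball and equal to $1$ near $0$. Then $\|\chi u_j^r\|_{H^1}\le Cr^{n/2-1}$ and $\|u_j^r\|_{C^1(K')}\le Cr^{n-2+2M}$. So the right side of \eqref{cross2} is $o(r^{n-2+k})$. Divide \eqref{cross2} by $r^{n-2+k}$ and rescale. The indicator function of $r^{-1}D$ converges a.e.\ to that of $\{x_n>0\}$, and dominated convergence gives
\[
\int_{x_n>0}\Big(\gamma_*\frac{x_n^k}{k!}\nabla h_1\cdot\nabla h_2+\frac{x_n^{k-1}}{(k-1)!}(b_*\cdot\nabla h_1)h_2+d_*\frac{x_n^{k-2}}{(k-2)!}h_1h_2\Big)dx=0 .
\]
Terms with a negative power of $x_n$ are absent. For $x_n>0$ we can write $h_j=\int e^{i\kappa\cdot x'-|\kappa|x_n}\hat h_j(\kappa)\,d\kappa$. By Plancherel's formula the last identity becomes
\[
\int_{\R^{n-1}}|\kappa|^{1-k}\Big(\gamma_*+i\,b_*'\cdot\frac\kappa{|\kappa|}-b_*\cdot e_n+2d_*\Big)\hat h_1(\kappa)\hat h_2(-\kappa)\,d\kappa=0 .
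\]
Translating $f_1^0$ in $x'$ shows that the integrand vanishes identically. For any $\kappa\ne0$ we can choose $f_1^0,f_2^0$ with $\hat h_1(\kappa)\hat h_2(-\kappa)\ne0$. So the bracket vanishes for all $\kappa\ne0$. Its odd part gives $b_*'=0$, and its even part is \eqref{jet}.
\end{proof}

\begin{cor}\label{flat}
Suppose that the $\hat L_j$ come from smooth fluids in $V$, and that \eqref{cross2} holds at three distinct positive frequencies. Then $[\gamma]$, $[b]$ and $[d]$ vanish to infinite order on $S$ at these frequencies.
\end{cor}

\begin{proof}
We prove the hypothesis of Proposition \ref{propjet} by induction on $k$, for the three frequencies together. For $k=0$ it is empty. Assume it for some $k$, and at a point $x_0\in S$ with a tangent plane put
\[
X_*=\p_\nu^{k-1}[\gamma X],\qquad m_*=\p_\nu^{k-2}[\gamma m],\qquad a_{*,l}=\p_\nu^{k-2}[\gamma a_{\omega_l}].
\]
These quantities are real. By \eqref{coeff} and Proposition \ref{propjet}, $X_*$ is parallel to $\nu$, and
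\[
\gamma_*=2\omega_l^2m_*,\qquad X_*\cdot\nu=2a_{*,l},\qquad l=1,2,3 .
\]
The first relation gives $\gamma_*=m_*=0$. If $k<2$, the second gives $X_*=0$. If $k\ge2$, it says that for each $l$,
\[
\tfrac12X_*\cdot\nu-(k-2)!\,t^{2-k}[\gamma a_{\omega_l}](x_0+t\nu)\to0\qquad\text{as }t\to0^+ .
\]
For each $t$ this expression has the form treated in Lemma \ref{three}. Hence $X_*=0$, and then $a_{*,l}=0$.

Thus all the derivatives of $[\gamma],[b],[d]$ of orders $k,k-1,k-2$ vanish at $x_0$. By Rademacher's theorem such points are dense in $S$, and the hypothesis follows for $k+1$.
\end{proof}

\end{document}
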